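\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\sv}{\mathrm{sv}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\sgn}{\mathrm{sign}}

\title[Alternating cochains and polylogarithms]{Alternating cochains on flag manifolds and the functional equations of polylogarithms}
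\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bloch proved that the five-term equation characterizes the dilogarithm among measurable functions, and Goncharov obtained an analogue for the trilogarithm. We solve the corresponding problem in every weight, for two classical generalizations of the five-term equation. The measurable solutions of the scissors relations of the Aomoto polylogarithm, on pairs of simplices in $\PP^n(\C)$, form a space of dimension $2^{n-1}$, with an explicit basis of single-valued periods. Over $\R$ the dimension is the $n$-th Fibonacci number. The alternating measurable solutions of the $(2n+1)$-term equation of the Grassmannian polylogarithm form, modulo coboundaries, a space of dimension $n-1$. More generally, we compute the whole alternating measurable cohomology of $\PGL_n$ acting on projective space. The proofs carry the alternating bicomplex of Bucher and Savini from the Furstenberg boundary to partial flag manifolds.
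\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be $\R$ or $\C$. We write $L^0(Y)$ for the space of complex valued measurable functions on $Y$, modulo equality almost everywhere. For $G=\PGL_n(\K)$ and $X=\PP^{n-1}(\K)$, the \emph{alternating measurable cohomology} $H^*_{m,\alt}(G\curvearrowright X)$ is the cohomology of the complex $L^0_{\alt}(X^{*+1})^G$ of invariant alternating functions. A cocycle of degree $2n-1$ is a function of configurations of $2n$ points satisfying
\begin{equation}\label{eq grass}
\sum_{i=0}^{2n}(-1)^i f(x_0,\dots,\widehat{x_i},\dots,x_{2n})=0 .
\end{equation}
For $n=2$ this is the five-term equation, and Bloch showed that it determines the dilogarithm.

\begin{thm}\cite[Theorem 7.4.4]{Bloch}\label{thm bloch}
For $\K=\C$ and $n=2$, every invariant alternating measurable solution of \eqref{eq grass} is a multiple of the Bloch--Wigner dilogarithm $D$ of the cross ratio.
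\end{thm}

Goncharov \cite{G1} found a functional equation for the trilogarithm and determined its continuous solutions. Besides the single-valued trilogarithm there is one more, namely $D(z)\log|z|$. In arbitrary weight there are two classical generalizations of the five-term equation. One is \eqref{eq grass}, which is satisfied by the Grassmannian polylogarithms \cite{GM,G4}. The other is the system of scissors relations of the Aomoto polylogarithms \cite{BMS,BGSV}. The construction of solutions has been much studied, most recently in \cite{KRS,Rojas}. The converse problem is to find \emph{all} measurable solutions. To our knowledge it was open in every weight $n\geq4$, even as to finite dimensionality. The known extensions of Theorem \ref{thm bloch} to other Lie groups \cite{Pieters,Monod,BS} concern the Furstenberg boundary, which differs from $X$ for $n\geq 3$. We solve the problem for both systems.

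Let $n\geq 1$ and let $E$ be the space of linear forms on $\K^{n+1}$. A \emph{simplex} is a tuple $L=(\ell_0,\dots,\ell_n)$ of independent points of $\PP(E)$, that is, of independent hyperplanes of $\PP^n$. We denote by $\Sigma$ the manifold of simplices. A pair $(L;M)$ is \emph{generic} if its $2n+2$ points are in general position. Let $\Sol_n(\K)$ be the space of all $f\in L^0(\Sigma\times\Sigma)$ with the following properties.
\begin{itemize}
\item[(S1)] $f$ is invariant under the diagonal action of $\GL(E)$.
\item[(S2)] $f$ is alternating in the points of $L$ and in the points of $M$.
\item[(S3)] For almost all collinear triples $a,b,c$, almost all $x=(x_2,\dots,x_n)$ and almost all $M$,
$$f(a,b,x;M)=f(a,c,x;M)+f(c,b,x;M),$$
and the same holds in the variable $M$.
\end{itemize}

Put $\omega_L=d\log(\ell_1/\ell_0)\wedge\dots\wedge d\log(\ell_n/\ell_0)$. These forms obey the relation in (S3), so a first solution is the integral
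$$s_n(L;M)=\int_{\PP^n(\C)}\omega_M\wedge\overline{\omega_L},$$
which converges absolutely on generic pairs. Further solutions come from the coproduct of \cite{BGSV}, which we write as in \cite[Section 2]{G2}. If $f$ and $f'$ are invariant functions of weights $n-k$ and $k$, set
\begin{equation}\label{eq conv}
(f*f')(L;M)=\sum_{I,J}\epsilon(I)\epsilon(J)\,
f(\ell_I\,|\,\ell_{\bar I};m_0,m_J)\;f'(m_J\,|\,\ell_0,\ell_I;m_{\bar J}).
\end{equation}
Here $I,J\subset\{1,\dots,n\}$ have $k$ and $n-k$ elements, and $\bar I,\bar J$ are their complements in $\{0,\dots,n\}$. The sign $\epsilon(I)$ is that of the shuffle of $\{1,\dots,n\}$ putting $I$ first. The symbol $(\ell_I\,|\,\cdots)$ denotes the configuration obtained by projecting to $\PP(E/\langle\ell_I\rangle)$. We write
$$s_{n_1,\dots,n_r}=s_{n_1}*(s_{n_2}*(\cdots*s_{n_r})),\qquad N_\C=\{1,2,3,\dots\},\qquad N_\R=\{1,3,5,\dots\}.$$

\begin{thm}\label{thm aomoto}
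For every $n\geq1$, the functions $s_{n_1,\dots,n_r}$ with $n_i\in N_\K$ and $n_1+\dots+n_r=n$ form a basis of $\Sol_n(\K)$. In particular $\dim\Sol_n(\C)=2^{n-1}$, and $\dim \Sol_n(\R)$ is the $n$-th term of the Fibonacci sequence $1,1,2,3,5,\dots$
\end{thm}

Thus over $\C$ exactly one new function appears in each weight, and every measurable solution is real analytic on generic pairs after modification on a null set.

To treat \eqref{eq grass}, recall that the continuous cohomology of $\GL_m(\K)$ is an exterior algebra on the Borel classes,
\begin{equation}\label{eq borel}
H^*_c(\GL_m(\K))=\Lambda(b_i:\ i\in N_\K,\ i\leq m),\qquad \deg b_i=2i-1 .
\end{equation}
For $\PGL_m(\K)$ one omits $b_1$. The class $b_i$ is additive under block sums and vanishes on $\GL_m(\K)$ when $m<i$. Evaluation on the orbit of a base point gives a map $H^*_{m,\alt}(G\curvearrowright X)\to H^*_c(G)$.

\begin{thm}\label{thm grass}
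Let $n\geq2$, $G=\PGL_n(\K)$ and $X=\PP^{n-1}(\K)$. The Poincar\'e series of $H^*_{m,\alt}(G\curvearrowright X)$ is
$$1+t^{2n-1}\sum_{\substack{m\in N_\K\\ 2\leq m\leq n}}\ \prod_{\substack{i\in N_\K\\ 2\leq i<m}}(1+t^{2i-1}).$$
In positive degrees, the image of the evaluation map is the ideal generated by $b_n$ if $n\in N_\K$, and is zero otherwise. In particular, for $\K=\C$ the invariant alternating measurable solutions of \eqref{eq grass} form, modulo coboundaries, a space of dimension $n-1$.
\end{thm}

For $n=2$ we recover Theorem \ref{thm bloch}. In general, the Grassmannian $n$-logarithm evaluates to a non-zero multiple of $b_n$ \cite{G4}, so it spans a complement to the $(n-2)$-dimensional kernel of the evaluation map in degree $2n-1$.

Theorem \ref{thm aomoto} also describes the measurable invariants of the scissors congruence groups $A_n(\K)$ of \cite{BMS,BGSV}, whose definition is recalled in Section \ref{sec explicit}.

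\begin{cor}\label{cor hodge}
Let $\varphi:A_n(\K)\to\C$ be a homomorphism whose restriction to generic pairs is Lebesgue measurable. Then $\varphi(L;M)$ depends only on the framed real Hodge--Tate structure of $(L;M)$, for every admissible pair. Such homomorphisms form a space isomorphic to $\Sol_n(\K)$.
\end{cor}

\begin{rem}
Measurability cannot be dropped, since a solution may be composed with any field automorphism of $\C$. We do not give closed formulas for the classes in the kernel of the evaluation map, and we do not treat the one-variable functional equations of $\mathrm{Li}_n$.
\end{rem}

The method comes from Monod \cite{Monod} and Bucher--Savini \cite{BS}. Monod studies a bicomplex of cochains on $G$ with values in functions on tuples of boundary points. Bucher and Savini observe that its alternating part is a bicomplex of its own, in which only the sign-isotypic part of the cohomology of a stabilizer survives. For Theorem \ref{thm grass} we apply this with $\Sym(q)$ acting on a torus, in place of the longest element of the Weyl group. For Theorem \ref{thm aomoto} we show that solutions are alternations, over two copies of the Weyl group, of functions on pairs of flags. The resulting spectral sequence is a bar complex. Its analysis, by dividing out the stabilization class, follows ideas of Galatius--Kupers--Randal-Williams \cite{GKRW} and Kupers--Rudenko--Sierra \cite{KRS}. The main theorem of \cite{KRS}, which concerns number fields, is used only to show that the $s_{n_1,\dots,n_r}$ are linearly independent.

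\section{Explicit solutions and single-valued periods}\label{sec explicit}

We begin with the lowest weights.

\begin{exm}
In weight one, (S3) is a form of Cauchy's equation, and $s_1$ is a multiple of the logarithm of the modulus of the cross ratio. In weight two, $s_{1,1}$ is a sum of four products of such logarithms. By \cite{BGSV} the function
$$\sum_{i,j=0}^2(-1)^{i+j}D(\ell_i\,|\,\ell_0,\dots,\widehat{\ell_i},\dots,\ell_2,m_0,\dots,\widehat{m_j},\dots,m_2)$$
is another solution. It vanishes on real pairs, in agreement with $\dim\Sol_2(\C)=2$ and $\dim\Sol_2(\R)=1$.
\end{exm}

Let $\F$ be a field of characteristic zero and $E$ an $\F$-vector space of dimension $n+1$. A \emph{face} of a tuple of points of $\PP(E)$ is a proper non-zero subspace spanned by some of them. A pair of tuples is \emph{admissible} if they have no common face. The $\Q$-vector space $A_n(\F)$ is generated by the admissible pairs $(L;M)$ of $(n+1)$-tuples, with the following relations. A pair is zero if $L$ or $M$ is not a simplex, the analogues of (S1) and (S2) hold, and
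\begin{equation}\label{eq add}
\sum_{i=0}^{n+1}(-1)^i(\ell_0,\dots,\widehat{\ell_i},\dots,\ell_{n+1};M)=0
\end{equation}
whenever all terms are admissible, and likewise in $M$. When three of the points are collinear, \eqref{eq add} is the relation in (S3).

Let $\HH=\bigoplus\HH_n$ be the Hopf algebra of framed rational Hodge--Tate structures. We use four known results.

\begin{itemize}
\item[(H1)] \cite{BGSV}, \cite[Section 5]{G3}. There is a linear map $h:A_n(\C)\to\HH_n$. It sends a generic pair to $H^n(\PP^n\smallsetminus L,M\smallsetminus L)$, framed by $\omega_L$ and by the simplex bounded by $M$. On generic pairs, the component of the coproduct in $\HH_{n-k}\otimes\HH_k$ is given by the sum in \eqref{eq conv}, with tensor products of values of $h$, up to a sign depending only on $n$ and $k$.

\item[(H2)] Comparing the splittings of the weight filtration given by the Hodge filtration and by its conjugate defines the single-valued period $\sv_n:\HH_n\to\C$. It depends only on the underlying real structure, and it is real analytic in variations. On generic pairs, $\sv_n\circ h$ is a non-zero constant multiple of $s_n$ \cite{BD}.

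\item[(H3)] For a number field $\F\subset\C$, the Hopf algebra $\HH(\F)$ of framed mixed Tate motives over $\F$ is isomorphic, as a graded coalgebra, to the tensor coalgebra on $\bigoplus_m K_{2m-1}(\F)\otimes\Q$ \cite{DG}. Hodge realization is a morphism $\HH(\F)\to\HH$. On $K_{2m-1}(\F)\otimes\Q$ the form $\sv_m$ is a non-zero multiple of the regulator. By \cite{Borel,Burgos} it is non-zero for $\F=\Q(i)$ and all $m$, and for $\F=\Q$ and $m$ odd.

\item[(H4)] The space $\HH_n(\F)$ is spanned by motivic multiple polylogarithms with arguments in $\F$ \cite[Theorem A and Corollary B]{KRS}. By the shuffle relations, the convergent iterated integrals $I(0;a_1,\dots,a_n;1)$ suffice, where $a_i\in\F$, $a_1\neq0$ and $a_n\neq1$. The Hodge realization of such an integral is $\pm h(L;M)$ for the following admissible pair \cite{G3}: $L$ consists of the hyperplanes $t_i=a_i$ and the hyperplane at infinity, and $M$ consists of $t_1=0$, $t_i=t_{i+1}$ and $t_n=1$.
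\end{itemize}

Let $\sv_{n_1,\dots,n_r}$ be the linear form on $\HH_n$ obtained by composing the iterated coproduct with $\sv_{n_1}\otimes\dots\otimes\sv_{n_r}$. Put $\F_\C=\Q(i)$ and $\F_\R=\Q$.

\begin{prop}\label{prop words}
On generic pairs, $\sv_{n_1,\dots,n_r}\circ h$ is a non-zero multiple of $s_{n_1,\dots,n_r}$. Hence $s_{n_1,\dots,n_r}$ is real analytic there and belongs to $\Sol_n(\K)$. The forms $\sv_{n_1,\dots,n_r}\circ h$ with $n_i\in N_\K$ are linearly independent on $A_n(\F_\K)$.
\end{prop}

\begin{proof}
The pairs occurring in \eqref{eq conv} are generic when $(L;M)$ is, so the first two assertions follow from (H1) and (H2). By (H4), it remains to prove that the forms $\sv_{n_1,\dots,n_r}$ are independent on $\HH_n(\F_\K)$. For $m\in N_\K$, use (H3) to choose a primitive element $e_m$ with $\sv_m(e_m)\neq0$. The value of $\sv_{n_1,\dots,n_r}$ on $e_{m_1}\otimes\dots\otimes e_{m_j}$ is zero if $j<r$. For $j=r$ it is non-zero exactly when $(m_1,\dots,m_r)=(n_1,\dots,n_r)$. The matrix of these values is therefore triangular and invertible.
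\end{proof}

\section{The bicomplex of functions on pairs of flags}\label{sec bicomplex}

In this section and the next, $G=\GL(E)$. A \emph{flag} is a chain $F$, possibly empty, of proper non-zero subspaces of $E$. Its \emph{type} is the set $I\subset\{1,\dots,n\}$ of their dimensions, and $\Fl_I$ is the variety of flags of type $I$. We write $F_i$ for the member of dimension $i$, and $F_{n+1}=E$. Two subspaces are \emph{transverse} if their intersection is $0$ or their sum is $E$. Two flags are transverse if all their members are. Transverse pairs of given types form a single $G$-orbit.

Let $T_k$ be the $\Q$-vector space with basis the flags with $k$ members, for $0\leq k\leq n$. With the simplicial boundary $\partial$, this is the augmented chain complex of the Tits building. For a simplex $L$ and $w\in\Sym(n+1)$, let $F^w$ be the complete flag with $F^w_i=\langle\ell_{w(0)},\dots,\ell_{w(i-1)}\rangle$, and put
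$$[L]=\sum_w\sgn(w)F^w\in T_n .$$
This is a cycle. It is alternating in $L$ and satisfies \eqref{eq add}, degenerate terms being counted as zero \cite{LS}. In the other direction, two transverse complete flags define a simplex
$$\Delta(\Phi,F)=(F_1\cap\Phi_{n+1},\ F_2\cap\Phi_n,\ \dots,\ F_{n+1}\cap\Phi_1).$$
Let $\Lambda(\Phi,F)$ be the lattice of subspaces generated by two flags. We need the following equivariant form of the Solomon--Tits contraction.

\begin{prop}\label{prop cone}
For $\Phi$ complete and $F$ transverse to $\Phi$ with $k<n$ members, there is a chain $c_\Phi(F)\in T_{k+1}$, depending equivariantly on $(\Phi,F)$ and involving only subspaces in $\Lambda(\Phi,F)$, such that
\begin{equation}\label{eq homotopy}
F-c_\Phi(\partial F)=\begin{cases}\partial c_\Phi(F)&\text{if $F$ is not complete,}\\ [\Delta(\Phi,F)]&\text{if $F$ is complete.}\end{cases}
\end{equation}
\end{prop}

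\begin{proof}
The lattice $\Lambda(\Phi,F)$ is finite and distributive and contains a complete flag, so its atoms are lines. All its elements are fixed by the stabilizer of $(\Phi,F)$. If $k<n$, this stabilizer contains a unipotent element $u\neq1$. The sum $U$ of the atoms is fixed pointwise by $u$, so $U\neq E$. The inclusions $W\supset W\cap U\subset U$ then contract the poset of proper non-zero elements $W$ of the lattice.

We argue by induction on $k$. For one pair $(\Phi,F)$ of each type, the chain $F-c_\Phi(\partial F)$ is a cycle in this poset, and we let $c_\Phi(F)$ be a filling. We extend the definition by equivariance, which is possible since the stabilizer fixes the filling.

If $F$ is complete, the poset consists of the faces of $\Delta(\Phi,F)$. Hence the cycle $F-c_\Phi(\partial F)$ is a multiple of $[\Delta(\Phi,F)]$. The subspace $F_i$ is moved by the stabilizer of $(\Phi,F\smallsetminus\{F_i\})$, so it is not in the corresponding lattice. Thus $F$ does not occur in $c_\Phi(\partial F)$, and the multiple is $1$.
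\end{proof}

From now on in this section the field is $\K$. A smooth equivariant map to a homogeneous space is a submersion, so it pulls null sets back to null sets. This justifies all the substitutions made below in identities that hold almost everywhere: each takes values in a single orbit, of flags, of simplices, or of the tuples occurring in a relation.

For a $\sigma$-finite measure space $\Omega$, let $\Add(\Omega)\subset L^0(\Omega\times\Sigma)$ consist of the functions which are alternating and satisfy the relation of (S3) in the variable $\Sigma$. Let $\delta$ be dual to $\partial$, and put $\mathrm{Alt}(\phi)(L)=\phi([L])$.

\begin{prop}\label{prop exact}
The following sequence is exact:
$$0\to L^0(\Omega)\xrightarrow{\delta}\bigoplus_{|I|=1}L^0(\Omega\times\Fl_I)\xrightarrow{\delta}\cdots\xrightarrow{\delta}L^0(\Omega\times\Fl_{\{1,\dots,n\}})\xrightarrow{\mathrm{Alt}}\Add(\Omega)\to0 .$$
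\end{prop}

\begin{proof}
We omit the variable in $\Omega$. If $\phi$ is killed by the outgoing map, then \eqref{eq homotopy} gives $\phi(F)=\phi(c_\Phi(\partial F))$ for almost every $(\Phi,F)$. By Fubini's theorem, $\phi\circ c_\Phi$ is a primitive of $\phi$ for almost every $\Phi$. It remains to show that $\mathrm{Alt}$ is onto.

Let $f\in\Add(\Omega)$, and write $L[i\to y]$ for $L$ with $\ell_i$ replaced by $y$. We claim that for $1\leq k\leq n$, almost every $L$ and almost every $y\in\langle\ell_0,\dots,\ell_k\rangle$,
\begin{equation}\label{eq subdiv}
f(L)=\sum_{i=0}^kf(L[i\to y]).
\end{equation}
For $k=1$ this is (S3). For $k\geq2$, let $y'=\langle\ell_0,y\rangle\cap\langle\ell_1,\dots,\ell_k\rangle$. By induction and by (S3) for the collinear points $\ell_0,y',y$,
$$f(L)=\sum_{i=1}^kf(L[i\to y'])=\sum_{i=1}^kf(L[0\to y,\,i\to y'])+\sum_{i=1}^kf(L[i\to y]).$$
The first sum on the right equals $f(L[0\to y])$, again by induction. This proves the claim.

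Now apply \eqref{eq subdiv} with $k=n$ and $y=\Phi_1$, and move $y$ to the last position in each term. In each term, the first $n$ points span a hyperplane $U$. Apply \eqref{eq subdiv} to them with $y=U\cap\Phi_2$, and continue in the same way. After $n$ steps we obtain
\begin{equation}\label{eq coning}
f(L)=\sum_w\sgn(w)\,f(\Delta(\Phi,F^w))
\end{equation}
for almost every $(L,\Phi)$. Hence $f=\mathrm{Alt}(f(\Delta(\Phi,\cdot)))$ for almost every $\Phi$.
\end{proof}

We consider the bicomplex
$$C^{p,q}=\bigoplus_{|I|+|J|=q}L^0(G^{p+1}\times\Fl_I\times\Fl_J)^G .$$
Its vertical differential is the homogeneous differential on $G$. Its horizontal differential is the total differential of $\delta$ in the two flag variables.

\begin{prop}\label{prop first}
The cohomology in degree $2n$ of the total complex of $C^{*,*}$ is isomorphic to $\Sol_n(\K)$.
\end{prop}

\begin{proof}
Normalizing $g_0=1$ identifies the $p$-th row with $\bigoplus L^0(G^p\times\Fl_I\times\Fl_J)$. Apply Proposition \ref{prop exact} in the first flag variable and then in the second. For almost every $\Phi$, the primitives and preimages constructed in the second variable remain alternating and satisfy (S3) in the first, by Fubini's theorem. So the row has cohomology only for $q=2n$. This cohomology is the space of invariant functions on $G^{p+1}\times\Sigma\times\Sigma$ satisfying (S2) and (S3). The total cohomology in degree $2n$ is then the space of vertical cocycles with $p=0$. These are the functions which do not depend on $g_0$, that is, the elements of $\Sol_n(\K)$.
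\end{proof}

For the other spectral sequence we use two standard facts. First, for a closed subgroup $Q<G$, the complex $L^0(G^{*+1}\times G/Q)^G$ computes $H^*_c(Q)$, compatibly with restrictions (\cite[Theorem 6]{Moore} and \cite[Theorem A]{AM}). Second, let $Q=Q'\ltimes U$ with $U$ unipotent, and suppose that a central element of $Q'$ acts on the Lie algebra of $U$ with all eigenvalues greater than $1$. Then
\begin{equation}\label{eq levi}
H^*_c(Q)\cong H^*_c(Q').
\end{equation}
Indeed, this element acts without eigenvalue $1$ on $H^j_c(U)=H^j(\mathrm{Lie}\,U)$ for $j>0$, so the Hochschild--Serre spectral sequence is concentrated in $j=0$.

Let $d_n$ be the number of sequences $(n_1,\dots,n_r)$ in $N_\K$ with sum $n$.

\begin{prop}\label{prop second}
The cohomology in degree $2n$ of the total complex of $C^{*,*}$ has dimension at most $d_n$.
\end{prop}

\begin{proof}
For $I\subset\{1,\dots,n\}$, let $G_I$ be the block diagonal subgroup with a cut after each position in $I$. Put $J'=\{n+1-j:j\in J\}$. The transverse pairs have full measure in $\Fl_I\times\Fl_J$. Their stabilizer is the intersection of the block upper triangular group with cuts $I$ and the block lower triangular group with cuts $J'$. It has the form $G_{I\cup J'}\ltimes U$. Choose integers $\lambda_i$ such that $\lambda_{i+1}-\lambda_i$ is $-1$ for $i\in I\smallsetminus J'$, is $1$ for $i\in J'\smallsetminus I$, and is $0$ otherwise. The matrix $\mathrm{diag}(2^{\lambda_i})$ is central in $G_{I\cup J'}$ and expands $U$. By \eqref{eq levi}, the vertical cohomology of the summand $(I,J)$ is $H^*_c(G_{I\cup J'})$.

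Suppose that $J\neq\emptyset$ and fix $i\in J'$. For $I\not\ni i$, the component of the differential from $(I,J)$ to $(I\cup\{i\},J)$ is an isomorphism on vertical cohomology. The summands with this fixed $J$ therefore form an acyclic complex. Filtering by $|J|$, we see that the subcomplex of all summands with $J\neq\emptyset$ is acyclic. The quotient by this subcomplex has a spectral sequence with first page
$$E_1^{p,q}=\bigoplus_{|I|=q}H^p_c(G_I),$$
where $d_1$ is the alternating sum of the restriction maps.

Let $R_m$ be the dual of $H^*_c(\GL_m(\K))$, with $R_0=\C$. Block sums make $R=\bigoplus_mR_m$ an augmented algebra. We call $m$ the rank and $p$ the internal degree. The page $E_1$ is dual to the rank $n+1$ part of the reduced bar complex of $R$, with $j=q+1$ tensor factors. So it suffices to bound the part of $\bigoplus_j\Tor^R_j(\C,\C)$ of rank $n+1$ with $p+j=2n+1$.

By \eqref{eq borel} and the additivity of the Borel classes,
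$$R=\bigoplus_m\Lambda(v_i:\ i\in N_\K,\ i\leq m)\,t^m\ \subset\ \Lambda(v_i:i\in N_\K)[t],$$
where $v_i$ has internal degree $2i-1$. The element $t$ is a central non-zero-divisor. Put $\bar R=R/tR$. For $m\geq1$ we have
$$\bar R_m=v_m\,\Lambda(v_i:\ i\in N_\K,\ i<m)$$
if $m\in N_\K$, and $\bar R_m=0$ otherwise. The product of elements of ranks $a,b\geq1$ involves only $v_i$ with $i\leq\max(a,b)<a+b$, so it vanishes in $\bar R$. Hence $\Tor_j^{\bar R}(\C,\C)=(\bar R_{>0})^{\otimes j}$. In rank $r$, this space is zero for $p+j<2r$. Its part with $p+j=2r$ has as a basis the tensors $v_{n_1}\otimes\dots\otimes v_{n_j}$ with $n_1+\dots+n_j=r$.

Finally, $\Tor^R_*(\bar R,\C)$ consists of two copies of $\C$, one in homological degree $0$ and one in homological degree $1$ and rank $1$. Change of rings gives exact sequences, preserving the internal degree,
$$\Tor^{\bar R}_{j-1}(\C,\C)_{\mathrm{rank}\ n}\longrightarrow\Tor^R_j(\C,\C)_{\mathrm{rank}\ n+1}\longrightarrow\Tor^{\bar R}_j(\C,\C)_{\mathrm{rank}\ n+1}.$$
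For $p+j=2n+1$, the terms on the right vanish, and those on the left have total dimension $d_n$.
\end{proof}

\section{Generic and admissible pairs}\label{sec moving}

The independence in Proposition \ref{prop words} was obtained on pairs which are admissible but not generic. To transfer it to generic pairs we use a discrete version of the argument of Section \ref{sec bicomplex}.

\begin{prop}\label{prop moving}
Let $\F$ be a field of characteristic zero. Then $A_n(\F)$ is spanned by generic pairs.
\end{prop}

\begin{proof}
Call two subspaces $\adm$-\emph{related} if they are distinct, and $\gen$-\emph{related} if they are transverse. Both conditions are Zariski open. For $\varepsilon\in\{\adm,\gen\}$, two flags or simplices are $\varepsilon$-related if all their members or faces are. For simplices this means that the pair is admissible, respectively generic. Let $D^\varepsilon\subset T\otimes T$ be the subcomplex spanned by the $\varepsilon$-related pairs of flags, and let $Z^\varepsilon$ be its space of cycles of degree $2n$.

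\smallskip
\emph{Step 1. The homology of $D^\varepsilon$ is concentrated in degree $2n$, and $Z^\varepsilon$ is spanned by the $[L]\otimes[M]$ with $L$ and $M$ $\varepsilon$-related.}

Suppose that $F$ is $\varepsilon$-related to a subspace $U$. We claim that for Zariski generic $\Phi$, so is every proper non-zero element of $\Lambda(\Phi,F)$. Extend $F$ to a complete flag $\tilde F$ which is $\varepsilon$-related to $U$, by choosing the missing members generically. Let $B$ be its stabilizer. Each element $W$ in question is a face of $\Delta(\Phi,\tilde F)$. As $\Phi$ runs over the flags transverse to $\tilde F$, the subspace $W$ runs over a $B$-orbit in a Grassmannian. The closure of this orbit contains the unique $B$-fixed point, which is a member of $\tilde F$. The claim follows by openness.

Put $\rho_\Phi(F)=[\Delta(\Phi,F)]$ and $c_\Phi(F)=0$ for complete $F$, and $\rho_\Phi(F)=0$ otherwise. Let $z$ be a cycle of $D^\varepsilon$. For generic $\Phi$, the chain $(c_\Phi\otimes1)z$ lies in $D^\varepsilon$ by the claim, and its boundary is $z-(\rho_\Phi\otimes1)z$ by \eqref{eq homotopy}. Repeating this in the second variable with a generic $\Phi'$, we find that $z$ is homologous in $D^\varepsilon$ to $(\rho_\Phi\otimes\rho_{\Phi'})z$. This vanishes if $\deg z<2n$. If $\deg z=2n$, it equals $z$ and has the required form.

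\smallskip
\emph{Step 2. We have $A_n(\F)\cong H_0(G,Z^{\adm})$.}

Let $\tilde A$ be defined like $A_n(\F)$, but without the invariance relation. The map $\pi:\tilde A\to Z^{\adm}$ given by $(L;M)\mapsto[L]\otimes[M]$ is equivariant, and it is onto by Step 1.

The relations \eqref{eq subdiv} are instances of \eqref{eq add}. Hence the derivation of \eqref{eq coning} is valid in $\tilde A$, provided that no face of a tuple occurring in it is a face of $M$. Each such face is a rational function of $\Phi$, equivariant under the torus fixing the points of $L$. If this function is constant, its value is invariant under the torus and so is a face of $L$. The proviso therefore holds for generic $\Phi$. Doing the same in the variable $M$, we obtain for every $x\in\tilde A$ and generic $(\Phi,\Phi')$
\begin{equation}\label{eq double}
x=\sum_{F,F'}\pi(x)_{F,F'}\,\bigl(\Delta(\Phi,F);\Delta(\Phi',F')\bigr),
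\end{equation}
where $\pi(x)_{F,F'}$ is the coefficient of $F\otimes F'$ in $\pi(x)$. Thus $\pi$ is injective.

\smallskip
\emph{Step 3. The inclusion $T=T\otimes T_0\subset D^\varepsilon$ induces an isomorphism on the hyperhomology of $G$.}

Filter the quotient by the length of the second flag. By Shapiro's lemma, it suffices to show that $H_*(P,T^\varepsilon_{F'})=0$ for every non-empty flag $F'$. Here $P$ is the stabilizer of $F'$, and $T^\varepsilon_{F'}$ is spanned by the flags $\varepsilon$-related to $F'$.

Choose a splitting $E=E_1\oplus\dots\oplus E_r$ of $F'$, so that $r\geq2$ and the members of $F'$ are the sums $E_1\oplus\dots\oplus E_j$ with $j<r$. Put $P'=\prod\GL(E_j)$. Call a subspace \emph{graded} if it is the sum of its intersections with the $E_j$. Any two flags have a common splitting, so each $P$-orbit of flags contains exactly one $P'$-orbit of graded flags. The stabilizer in $P$ of a graded flag is the semidirect product of its stabilizer in $P'$ and a unipotent group $U$. The central element of $P'$ acting on $E_j$ by $2^{-j}$ acts on the quotients of a central series of $U$ by positive powers of $2$. For $i>0$, its action on $H_i(U,\Q)$ is therefore annihilated by a polynomial which does not vanish at $1$. As in \eqref{eq levi}, the two stabilizers have the same rational homology.

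Consequently $H_*(P,T^\varepsilon_{F'})$ is the hyperhomology of $P'$ with coefficients in the augmented chain complex of the poset $\mathcal P^\varepsilon$ of proper non-zero graded subspaces $\varepsilon$-related to $F'$. We show that this poset is contractible. Put $E'=E_1\oplus\dots\oplus E_{r-1}$.

A graded subspace transverse to $E'$ contains $E_r$ or is contained in it. So $\mathcal P^{\gen}$ is a cone with vertex $E_r$.

In $\mathcal P^{\adm}$, the subspaces $W\not\supset E'$ form a subposet which is contracted by $W\subset W+E_r\supset E_r$. The other elements are the $W=E'\oplus W_r$ with $0\neq W_r\subsetneq E_r$. Attach them in order of increasing dimension. Each is attached along the poset of elements below it. This is the poset $\mathcal P^{\adm}$ of the decomposition $E_1\oplus\dots\oplus E_{r-1}\oplus W_r$, which is contractible by induction on $\dim E$. This completes Step 3.

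\smallskip
By Step 1, $H_0(G,Z^\varepsilon)=H_{2n}(G,D^\varepsilon)$. By Step 3, the map $H_0(G,Z^{\gen})\to H_0(G,Z^{\adm})$ is therefore an isomorphism. Its source is spanned by generic pairs, and its target is $A_n(\F)$.
\end{proof}

\section{Proof of Theorems \ref{thm aomoto} and \ref{thm grass}}

\begin{proof}[Proof of Theorem \ref{thm aomoto}]
Propositions \ref{prop first} and \ref{prop second} give $\dim\Sol_n(\K)\leq d_n$. By Proposition \ref{prop words}, the $d_n$ functions in the statement are solutions. Suppose that a linear combination of them vanishes almost everywhere. By continuity it vanishes on all generic pairs, and in particular on those defined over $\F_\K$. By Proposition \ref{prop moving}, the corresponding combination of the forms $\sv_{n_1,\dots,n_r}\circ h$ vanishes on $A_n(\F_\K)$. By Proposition \ref{prop words}, its coefficients are zero.

There are $2^{n-1}$ compositions of $n$. The numbers of compositions into odd parts satisfy $d_1=d_2=1$ and $d_n=d_{n-1}+d_{n-2}$.
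\end{proof}

\begin{proof}[Proof of Corollary \ref{cor hodge}]
By Theorem \ref{thm aomoto}, $\varphi$ agrees almost everywhere with a unique linear combination of the forms $\sv_{n_1,\dots,n_r}\circ h$ with $n_i\in N_\K$. These depend only on the real Hodge--Tate structure. After subtracting this combination, we must show that if $\varphi$ vanishes almost everywhere, then $\varphi=0$.

Let $F$ and $F'$ be transverse complete flags. The map
$$(g,\Phi,\Phi')\longmapsto\bigl(g\Delta(\Phi,F);g\Delta(\Phi',F')\bigr)$$
pulls null sets back to null sets, because the orbit of $(F,F')$ is open. Since $\varphi$ is invariant, $\varphi(\Delta(\Phi,F);\Delta(\Phi',F'))=0$ for almost every $(\Phi,\Phi')$. By \eqref{eq double}, $\varphi$ vanishes on every generic pair. Proposition \ref{prop moving} then gives $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm grass}]
We return to $G=\PGL_n(\K)$ and $X=\PP^{n-1}(\K)$, and consider the bicomplex
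$$C^{p,q}_{\alt}=L^0(G^{p+1},L^0_{\alt}(X^q))^G,\qquad p,q\geq0 .$$
Its rows are exact, as in \cite[Proposition 7]{BS}: normalize $g_0=1$, and obtain a primitive by fixing one point of $X$ outside a null set. So its total complex is acyclic.

For $q\geq n+1$, the group $G$ acts freely and properly on generic $q$-tuples, so the $q$-th column has cohomology only for $p=0$. For $2\leq q\leq n+1$, it acts transitively on them, so $L^0_{\alt}(X^q)^G=0$. Let $\bar C$ be the quotient of $C_{\alt}$ by the columns $q\geq n+1$. The long exact sequence gives
$$H^j(\mathrm{Tot}\,\bar C)\cong H^j_{m,\alt}(G\curvearrowright X)\qquad(j\geq1).$$
A cocycle $f$ of degree $j$ corresponds, up to signs, to the family of cochains $f(g_0x,\dots,g_px,x_1,\dots,x_q)$ with $p+q=j$, where $x$ is the base point. So the evaluation map is, up to sign, the edge map to the column $q=0$.

For $q\leq n$, let $Q_q$ be the stabilizer of the first $q$ coordinate points. Its Levi factor consists of the block matrices $\mathrm{diag}(t_1,\dots,t_q,g)$ with $g\in\GL_{n-q}(\K)$, modulo scalars. Put $B_m=\Lambda(b_i:\ i\in N_\K,\ 2\leq i\leq m)$. By \eqref{eq borel} and \eqref{eq levi}, we have $H^*_c(Q_0)=B_n$ and, for $1\leq q<n$,
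$$H^*_c(Q_q)=\Lambda(u_1,\dots,u_q)\otimes B_{n-q},\qquad u_j=\log|t_j|-\frac{\log|\det g|}{n-q}.$$
For $q=n$ we put $u_j=\log|t_j|$, and $H^*_c(Q_n)$ is the exterior algebra on the differences $u_j-u_1$.

A permutation of the $q$ points is realized by an element normalizing $Q_q$. As in \cite[Proposition 8]{BS}, it acts on $H^*_c(Q_q)$ by conjugation. So it permutes the $u_j$ and fixes the $b_i$, and the cohomology of the $q$-th column of $\bar C$ is the sign-isotypic part of $H^*_c(Q_q)$. A monomial in the $u_j$ has zero alternation if it omits two of the variables. The sign-isotypic part of $\Lambda(u_1,\dots,u_q)$ is therefore spanned by
$$\alpha_q=u_1\cdots u_q,\qquad\beta_q=\sum_{j=1}^q(-1)^{j-1}u_1\cdots\widehat{u_j}\cdots u_q .$$
With $\alpha_0=1$, the $q$-th column of the first page is $\alpha_qB_{n-q}\oplus\beta_qB_{n-q}$, where $\beta_0$ and $\alpha_n$ are omitted. Figure \ref{fig} shows the case $n=3$.

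\begin{figure}[ht]
$$\begin{array}{c|ccccccc}
p=8& \mathbf{b_2b_3}&&&&&&\\
5& \mathbf{b_3}&&&&&&\\
4& &&\boldsymbol{\alpha}_{\mathbf 1}\mathbf{b_2}&&&&\\
3& b_2&\to&\beta_1b_2&&&&\\
2& &&&&\alpha_2&\to&\beta_3\\
1& &&\alpha_1&\to&\beta_2&&\\
0& 1&\to&\beta_1&&&&\\ \hline
 & q=0&&1&&2&&3
\end{array}$$
\caption{The first page for $\PGL_3(\C)$. The classes in bold survive.}\label{fig}
\end{figure}

Up to a non-zero constant, $d_1$ is restriction to $Q_{q+1}$ followed by alternation. Restriction sends $u_j$ to $u_j-u_{q+1}/(n-q)$. Substituting $u_{q+1}$ for one factor of $u_1\cdots u_q$ changes the sign of its alternation. Hence the alternation of the restriction of $\alpha_q$ is
$$\Bigl(1+\frac q{n-q}\Bigr)\mathrm{Alt}(u_1\cdots u_q),$$
which is a non-zero multiple of $\beta_{q+1}$. The restriction of $\beta_q$ has degree $q-1$ in $q+1$ variables, so its alternation vanishes.

Cup product with cocycles on $G$ makes the spectral sequence a module over $H^*_c(G)=B_n$. So $d_1$ kills $\beta_qB_{n-q}$ and maps $\alpha_qB_{n-q}$ onto $\beta_{q+1}B_{n-q-1}$. The kernel of the latter map is $\alpha_qb_{n-q}B_{n-q-1}$ if $n-q\in N_\K$ and $n-q\geq2$, and is zero otherwise. We obtain
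$$E_2=\bigoplus_{m\in N_\K,\ 2\leq m\leq n}\alpha_{n-m}\,b_m\,B_{m-1},$$
where the summand of index $m$ lies in the column $q=n-m$.

The module generators $\alpha_{n-m}b_m$ all have total degree $2(n-m)+2m-1=2n-1$. Since $B_{m-1}$ has no element of degree one, $E_2$ vanishes in total degree $2n$. All higher differentials therefore vanish on the generators, and hence on $E_2$. This gives the Poincar\'e series, the constant term being $H^0_{m,\alt}(G\curvearrowright X)=\C$. The image of the evaluation map in positive degrees is the column $q=0$ of $E_2$. It equals $b_nB_{n-1}$ if $n\in N_\K$, and is zero otherwise.
\end{proof}

\begin{thebibliography}{GKRW20}

\bibitem[AM13]{AM} T. Austin and C. C. Moore, \emph{Continuity properties of measurable group cohomology}, Math. Ann. 356 (2013), 885--937.

\bibitem[BGSV90]{BGSV} A. Beilinson, A. Goncharov, V. Schechtman and A. Varchenko, \emph{Aomoto dilogarithms, mixed Hodge structures and motivic cohomology of pairs of triangles on the plane}, The Grothendieck Festschrift I, Progr. Math. 86, Birkh\"auser, 1990, 135--172.

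\bibitem[BMS87]{BMS} A. Beilinson, R. MacPherson and V. Schechtman, \emph{Notes on motivic cohomology}, Duke Math. J. 54 (1987), 679--710.

\bibitem[Blo00]{Bloch} S. Bloch, \emph{Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves}, CRM Monograph Series 11, Amer. Math. Soc., 2000.

\bibitem[Bor74]{Borel} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 235--272.

\bibitem[BD21]{BD} F. Brown and C. Dupont, \emph{Single-valued integration and double copy}, J. Reine Angew. Math. 775 (2021), 145--196.

\bibitem[BS23]{BS} M. Bucher and A. Savini, \emph{Alternating cochains on Furstenberg boundaries and measurable cohomology}, arXiv:2306.17294.

\bibitem[Bur02]{Burgos} J. I. Burgos Gil, \emph{The regulators of Beilinson and Borel}, CRM Monograph Series 15, Amer. Math. Soc., 2002.

\bibitem[DG05]{DG} P. Deligne and A. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 1--56.

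\bibitem[GKRW20]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem[GM82]{GM} I. Gelfand and R. MacPherson, \emph{Geometry in Grassmannians and a generalization of the dilogarithm}, Adv. Math. 44 (1982), 279--312.

\bibitem[Gon95]{G1} A. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995), 197--318.

\bibitem[Gon00]{G2} A. Goncharov, \emph{Geometry of the trilogarithm and the motivic Lie algebra of a field}, arXiv:math/0011168.

\bibitem[Gon02]{G3} A. Goncharov, \emph{Periods and mixed motives}, arXiv:math/0202154.

\bibitem[Gon05]{G4} A. Goncharov, \emph{Polylogarithms, regulators, and Arakelov motivic complexes}, J. Amer. Math. Soc. 18 (2005), 1--60.

\bibitem[KRS26]{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.

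\bibitem[LS76]{LS} R. Lee and R. Szczarba, \emph{On the homology and cohomology of congruence subgroups}, Invent. Math. 33 (1976), 15--53.

\bibitem[Mon20]{Monod} N. Monod, \emph{The cohomology of semi-simple Lie groups, viewed from infinity}, arXiv:2011.12210.

\bibitem[Moo76]{Moore} C. C. Moore, \emph{Group extensions and cohomology for locally compact groups. III}, Trans. Amer. Math. Soc. 221 (1976), 1--33.

\bibitem[Pie15]{Pieters} H. Pieters, \emph{The boundary model for the continuous cohomology of $\mathrm{Isom}^+(\mathbb H^n)$}, arXiv:1507.04915.

\bibitem[Roj26]{Rojas} J. D. Rojas, \emph{On explicit formulas for Grassmannian polylogarithms and Gelfand--MacPherson forms}, arXiv:2610.35754.

\end{thebibliography}

\end{document}
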